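\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\H{\mathcal{H}}
\def\S{\mathcal{S}}
\def\ind{\mathrm{ind}}
\def\hb{\hfill$\Box$\medskip}

\title{Infinitely many closed characteristics on star-shaped hypersurfaces with a free time reversal or a non-abelian symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Let $\Sigma\subset\C^n$ be a smooth compact star-shaped hypersurface. We prove that $\Sigma$ carries infinitely many closed characteristics if it is invariant under an anti-unitary map without non-zero fixed vectors. The same holds if $\Sigma$ has a group of symmetries preserving no complex line, provided that $\Sigma=-\Sigma$ or that the group is finite and supersolvable. No convexity, index or non-degeneracy condition is assumed.}
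\end{abstract}

{\bf Key words}: Closed characteristics; Star-shaped hypersurfaces; Time reversal; Dual action; Smith theory

{\bf AMS Subject Classification}: 37J46, 58E05, 53D10.

\section{Introduction and sketch of proofs}

\subsection{Introduction}

The closed geodesic problem asks for infinitely many closed geodesics on a compact Riemannian manifold. It was solved for $S^2$ by Franks \cite{Fra} and Bangert \cite{Ban}, and recently for all spheres \cite{OAI} and for simply connected manifolds \cite{SC}. The analogous statement for general Reeb flows is false: an irrational ellipsoid in $\C^n$ has only $n$ closed characteristics. A Riemannian geodesic flow has one feature that the ellipsoid lacks, namely a time reversal $v\mapsto-v$ without fixed points. This suggests the corresponding problem on the standard contact sphere. Does a time reversal without fixed points force infinitely many closed characteristics on a star-shaped hypersurface? We answer this for linear reversals in every dimension.

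Let $V=\C^n$, and let $\Sigma\subset V$ be a smooth compact hypersurface which encloses the origin and is transverse to the radial vector field. Write $\Sigma=H^{-1}(1)$ with $H$ positively homogeneous of degree two, and let $\phi^t$ be the flow of
\begin{equation}\label{1.1}
\dot z=i\nabla H(z).
\end{equation}
A {\it closed characteristic} is a periodic orbit $x\subset\Sigma$ of this flow, regarded as a set. Its minimal period is $T_x$ and its linearized Poincar\'e map is $P_x\in\mathrm{Sp}(2n-2)$. We call $\Sigma$ {\it non-degenerate} if no $P_x$ has a root of unity as an eigenvalue.

A {\it symmetry} of $\Sigma$ is a unitary or anti-unitary map $\gamma$ with $\gamma\Sigma=\Sigma$. A unitary symmetry commutes with the flow, and an anti-unitary one satisfies $\gamma\phi^t=\phi^{-t}\gamma$.

Our results are as follows.

\medskip
{\bf Theorem 1.1.} {\it If $\Sigma$ has an anti-unitary symmetry without non-zero fixed vectors, then $\Sigma$ carries infinitely many closed characteristics.}

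\medskip
{\bf Theorem 1.2.} {\it Let $\Gamma$ be a group of symmetries of $\Sigma$ which preserves no complex line. Suppose that $\Sigma=-\Sigma$, or that $\Gamma$ is finite and supersolvable. Then $\Sigma$ carries infinitely many closed characteristics.}

\medskip
{\bf Theorem 1.3.} {\it In either theorem, if $\Sigma$ is also non-degenerate, then $\sum_x1/T_x=\infty$.}

\medskip
The basic example for Theorem 1.1 is multiplication by $j$ on $\mathbb H^m=\C^{2m}$. For $m=1$ the theorem contains that of Franks and Bangert, since the unit cotangent bundle of a Riemannian $2$-sphere is doubly covered by a $j$-invariant star-shaped hypersurface. Theorem 1.2 covers finite nilpotent, dihedral and metacyclic groups, and their action on $\Sigma$ need not be free. Applying Theorem 1.1 to the map $q+ip\mapsto Oq-iOp$ gives the following.

\medskip
{\bf Corollary 1.4.} {\it Let $U:\R^n\to\R$ be smooth and proper, with $q\cdot\nabla U(q)>0$ for $q\ne0$. If $U$ is invariant under an orthogonal map $O$ without real eigenvalues, then $\ddot q=-\nabla U(q)$ has infinitely many distinct periodic orbits at every energy above $U(0)$.}

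\medskip
We recall what is known. Rabinowitz \cite{Rab} found one closed characteristic on every star-shaped hypersurface, and Hu and Long \cite{HuL} found two in the non-degenerate case. Liu, Long and Zhu \cite{LLZ} found $n$ on centrally symmetric convex hypersurfaces. \c Cineli, Ginzburg and G\"urel \cite{CGG1} found $n$ on all dynamically convex ones, and Fan and Zhao \cite{FaZ} found $n$ in the non-degenerate case when all mean indices are at least one.

Criteria for infinitely many closed characteristics come from results of Hofer--Zehnder type. In $\C^2$ there are two or infinitely many \cite{CHHL1}, and when there are two their periods are incommensurable \cite{CHHL2}. For $n=2$, Theorems 1.1 and 1.2 follow from this. In higher dimensions the closest results are those of \cite{CGG1,CGG2}, which assume non-degeneracy and dynamical convexity. To my knowledge, Theorems 1.1--1.3 are new for $n\ge3$.

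\medskip
{\bf Remark 1.5.} The irrational ellipsoid is invariant under complex conjugation and under all diagonal unitary maps. So the hypotheses on fixed vectors and invariant lines cannot simply be dropped. We do not decide whether every non-abelian unitary symmetry group forces infinitely many closed characteristics. We also do not prove the general conjecture that every star-shaped hypersurface carries at least $n$.

\subsection{Sketch of proofs}

The three theorems follow from one statement about hypersurfaces with few closed characteristics. Consider the condition

\medskip
{\bf (C)} {\it Either $\Sigma$ has finitely many closed characteristics, or $\Sigma$ is non-degenerate and $\sum_x1/T_x<\infty$.}

\medskip
{\bf Theorem 1.6.} {\it Let $g$ be a unitary symmetry of $\Sigma$ of prime order $\ell$ without non-zero fixed vectors, and assume {\rm (C)}. Then some closed characteristic is mapped to itself by every symmetry of $\Sigma$ that normalizes $G=\langle g\rangle$.}

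\medskip
For $j\in\Z_\ell$ we study solutions with $z(s+T)=g^jz(s)$ through a sublevel set $X_{T,j}$ of a dual action functional. The group $G$ acts freely on this set. The cohomology of $X_{T,j}/G$ has a part coming from $BG$, of dimension $\ind_{T,j}$, and a remainder, of dimension $B_{T,j}$. The proof has three steps.

{\bf Step 1.} Under (C), $B_{T,0}$ is bounded on average, uniformly in $T$ (Proposition 3.3).

{\bf Step 2.} Smith theory for the rotation of loops gives (Proposition 3.4)
\[
B_{\ell T,0}\ \ge\ B_{T,0}+\Delta_T,\qquad
\Delta_T=\sum_{j\ne0}B_{T,j}+\Big|\ind_{\ell T,0}-\sum_j\ind_{T,j}\Big| .
\]
Hence the average of $\Delta_T$ tends to zero along $T=\ell^k$.

{\bf Step 3.} If $\Delta_T$ vanishes on both sides of a critical level, then at most one closed characteristic is homologically visible at that level in the classes $j\neq0$. Such a closed characteristic is preserved by the symmetries.

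\medskip
The idea of iterating a Smith inequality against a uniform bound is due to Shelukhin \cite{She}. It was carried out with generating functions by Allais \cite{All}, and for Reeb flows in \cite{CGG1}. The index and the comparison with a join in Proposition 3.2 follow Givental \cite{Giv}; see \cite{GKPS} for lens spaces. The dual action is used as in Ekeland \cite{Eke} and Viterbo \cite{Vit}, and Lemma 2.3 is the argument of Gromoll and Meyer \cite{GM2}. The main new ingredients are the torsion bound in Proposition 3.2 and the refined inequality of Step 2.

Throughout, (co)homology is singular with coefficients in $\F=\F_\ell$, and $\dim H^*$ denotes total dimension. Vector spaces of loops carry their real inner products, and their dimensions are real dimensions.

\section{The dual action functional}

In Sections 2 and 3 we assume the hypotheses of Theorem 1.6. Choose $\alpha,\beta,\Lambda>0$ with
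\[
\tfrac{\alpha}{2}|z|^2\le H(z)\le\tfrac{\beta}{2}|z|^2,\qquad \|H''(z)\|\le\Lambda\quad(z\ne0).
\]
Put $A=2\beta/\alpha$, and fix $\kappa>2(A+1)\Lambda$ with $\kappa/\pi\notin\Q$. By (C), the set
\[
\S=\bigcup_x\frac{T_x}{\ell}\,\Z
\]
is closed and discrete in $\R$.

For rational $T>0$ and $j\in\Z_\ell$ let
\[
\H_{T,j}=\{u\in L^2_{loc}(\R,V)\mid u(s+T)=g^ju(s)\},
\]
with the $L^2$ product over $[0,T]$. The operator $D=-i\frac{d}{ds}+\kappa$ is self-adjoint on $\H_{T,j}$, with eigenvalues in $\kappa+\frac{2\pi}{\ell T}\Z$. So it has a compact inverse $R$. We will use the following observation twice:
\begin{equation}\label{2.1}
\begin{minipage}{0.85\textwidth}
If $u$ is supported in an interval $J$ and $\int_Je^{i\kappa s}u\,ds=0$, then $Dz=u$ has a solution supported in $J$. Thus $Ru$ does not depend on $T$ or on the boundary condition.
\end{minipage}
\end{equation}
Indeed, $Dz=u$ means $(e^{i\kappa s}z)'=ie^{i\kappa s}u$.

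A {\it coefficient} is a measurable $T$-periodic function $a$ with $|a|\le A+1$. The function $K_a(s,z)=a(s)H(z)+\frac\kappa2|z|^2$ has $z$-Hessian between $\kappa/2$ and $3\kappa/2$. Let $K_a^*$ be its Legendre transform in $z$, and put
\[
\Psi_a(u)=\int_0^TK_a^*(s,u)\,ds-\frac12\langle Ru,u\rangle,\qquad
X_{T,j}(a)=\{u\in\H_{T,j}\mid\Psi_a(u)<0\}.
\]
The functional $\Psi_a$ is $C^1$, homogeneous of degree two and $G$-invariant, and it decreases as $a$ increases. The group $G$ acts freely on $X_{T,j}(a)$.

A function $u$ is critical for $\Psi_a$ if and only if $z=Ru$ solves $\dot z=ia(s)\nabla H(z)$. Hence non-zero critical points correspond to vectors $z_0\neq0$ with $\phi^t(z_0)=g^jz_0$, where $t=\int_0^Ta$. We call $a$ {\it regular} if there are none. This holds whenever $\int_0^Ta\notin\S$. A constant $a$ with $aT\notin\S$ is regular for every pair $(T,j)$ and also for $(\ell T,0)$.

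If $aH$ is replaced by $\frac b2|z|^2$ with $b$ constant, the functional becomes the quadratic form $\frac{1}{2(\kappa+b)}\|u\|^2-\frac12\langle Ru,u\rangle$. Its negative space is the sum of the eigenspaces of $D$ with eigenvalues in $(0,\kappa+b)$. The dimension $d(b)$ of this space satisfies
\begin{equation}\label{2.2}
\big|d(b)-n(\kappa+b)T/\pi\big|\le2n .
\end{equation}
The set where the form is negative is $G$-homotopy equivalent to the unit sphere of that space.

Let $E\subset\H_{T,j}$ be the sum of the eigenspaces of $D$ with eigenvalues in $[-2\kappa,2\kappa]$, and let $S(E)$ be its unit sphere.

\medskip
{\bf Lemma 2.1.} {\it For $e\in E$, the functional $\Psi_a$ has a unique minimum $e+w(e)$ on $e+E^\perp$. The function $\psi_a(e)=\Psi_a(e+w(e))$ is $C^1$ and homogeneous of degree two, and its critical points correspond to those of $\Psi_a$. The set $X_{T,j}(a)$ is equivariantly homotopy equivalent to $\{e\in S(E)\mid\psi_a(e)<0\}$.}

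{\bf Proof.} The map $\nabla K_a^*$ is Lipschitz and strongly monotone with constant $2/(3\kappa)$, while $\|R\|<1/(2\kappa)$ on $E^\perp$. So $\Psi_a$ is uniformly convex along $E^\perp$, and it is non-negative on $E^\perp$. This gives $w$ and $\psi_a$. For the homotopy equivalence, move $e+w$ linearly to $e+w(e)$ and then normalize $e$. By uniqueness of $w(e)$, the construction commutes with every isometry preserving $E$ and $\Psi_a$. \hb

We identify $X_{T,j}(a)$ with this finite dimensional model whenever convenient.

\medskip
{\bf Lemma 2.2.} {\it If $a$ is regular, then $X_{T,j}(a)$ and $X_{T,j}(a)/G$ have finite dimensional cohomology. Along an $L^\infty$-continuous path of regular coefficients, the $G$-homotopy type of $X_{T,j}(a)$ is constant. If the path is increasing, the inclusions are $G$-homotopy equivalences. The homotopy type is also constant when $H$ varies continuously in $C^2$ on the unit sphere, as long as $\|aH''\|\le\kappa/2$ and no non-zero critical point appears.}

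{\bf Proof.} By Euler's identity, a critical point of $\psi_a|_{S(E)}$ with value $0$ is a critical point of $\psi_a$. So $0$ is a regular value on the compact manifold $S(E)$. The functions $\psi_a$ vary continuously in $C^1$, and the claims follow from the flow of an invariant pseudo-gradient field near the zero level. \hb

Now let $a$ be constant. Then $\Psi_a$ is invariant under translations of $s$, which give a circle action. Moreover $\partial_a\psi_a(e)<0$ for $e\neq0$, because $\partial_aK_a^*=-H\circ\nabla K_a^*$. Hence there is a continuous function $f:S(E)\to[0,A+1]$, which is $C^1$ where $0<f<A+1$, such that
\[
\{\psi_a<0\}\cap S(E)=\{f<a\}\qquad\text{for }0<a<A+1 .
\]
The critical set of $f$ at level $a$ is a finite union of circles. There is one circle for each closed characteristic on which $\phi^{aT}=g^j$.

The function $f$ is smooth near these circles. To see this, note that a non-zero critical point $u$ of $\Psi_a$ is smooth and nowhere zero. On continuous loops, the equation for $w(e)$ is smooth near $u$, and its linearization is injective and Fredholm of index zero. So the implicit function theorem applies.

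Suppose that $a$ is the only critical value in $[a_-,a_+]$, with $a_-<a<a_+$. Then $H^*(X_{T,j}(a_+),X_{T,j}(a_-))$ is the direct sum of the {\it local groups}
\[
H^*(\{f<a\}\cup C,\{f<a\})
\]
of the critical circles $C$; see \cite{Cha}. The same holds after dividing by $G$. In both cases the local pair is a bundle over a circle, whose fiber is the local pair of an isolated critical point on a normal slice. The Wang sequence gives:
\begin{equation}\label{2.3}
\begin{minipage}{0.85\textwidth}
A local group has Euler characteristic zero, and its dimension is at most twice that of the local group on the slice.
\end{minipage}
\end{equation}

{\bf Lemma 2.3.} {\it There is a constant $c_1$ such that, for $j=0$, $T\in\N$ and $a\in[1/2,A]$, the local group of every critical circle has dimension at most $c_1$.}

{\bf Proof.} Let the circle belong to $x$, with $aT=kT_x$. The kernel of the Hessian of $f$ on the slice is isomorphic to $\ker(P_x^k-1)$. In the non-degenerate case we may therefore take $c_1=2$.

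Suppose there are finitely many closed characteristics. Let $N$ be the least common multiple of the orders of the roots of unity among the eigenvalues of all $P_x$. Put $k'=\gcd(k,N)$ and $m=k/k'$. Translation by $T/m$ generates an action of $\Z_m$ on the slice. Its fixed set is the slice for the problem of length $T'=T/m$, and $f$ restricts to the corresponding function for that problem.

The gradient of $f$ is tangent to this fixed set. The fixed set also contains the kernel of the Hessian, since $\ker(P_x^k-1)=\ker(P_x^{k'}-1)$. In this situation the two local groups on the slices agree up to a shift of degree, by the shifting theorem and Lemma 7 of \cite{GM1}.

There are finitely many pairs $(x,k')$. For each of them, $T'=k'T_x/a$ ranges over a compact interval, on which $D$ is invertible except at finitely many points. Between these points the critical circle varies continuously and is uniformly isolated. So its local group is constant there \cite[Chapter I]{Cha}; enlarging $E$ does not change it. Thus only finitely many dimensions occur. \hb

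{\bf Lemma 2.4.} {\it There are constants $c_2$ and $T_0$ such that, for every integer $T\ge T_0$ and every regular constant $a\in[1,A]$,
\[
\dim\widetilde H^*(X_{T,0}(a))\le c_1\,\nu(aT),
\]
where $\nu(t)$ is the number of pairs $(x,k)$ with $k\in\N$ and $t-c_2\le kT_x\le t$.}

{\bf Proof.} Let $J\subset[0,T]$ be an interval. Let $a_J$ be the coefficient equal to $0$ on $J$ and to $a$ elsewhere. We first show that the inclusion $X_{T,0}(a_J)\subset X_{T,0}(a)$ is null-homotopic once $|J|\ge\lambda$, where $\lambda$ is independent of $T$ and $a$.

For $b\in\{0,\alpha\}$, let $\Psi^b$ be obtained from $\Psi_a$ by replacing $K_a^*$ on $J$ with $|u|^2/(2(\kappa+b))$. Then
\[
\Psi_a\le\Psi^\alpha\le\Psi^0=\Psi_{a_J}.
\]
Let $L_J\subset L^2(J,V)$ be the subspace where $\int_Je^{i\kappa s}\xi\,ds=0$. It has codimension $2n$. For $\eta\in L^2(J,V)$ and $\xi\in L_J$ put
\[
q_b(\eta,\xi)=\Big\langle\eta,\frac{\xi}{\kappa+b}-R\xi\Big\rangle .
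\]
By (\ref{2.1}), for $u\in\H_{T,0}$ and $\xi\in L_J$,
\begin{equation}\label{2.4}
\Psi^b(u+\xi)=\Psi^b(u)+q_b(u|_J,\xi)+\tfrac12q_b(\xi,\xi).
\end{equation}
Also by (\ref{2.1}), the form $q_b$ on $L_J$ can be computed with any quasi-periodic boundary condition on $J$ for which $D$ is invertible. Counting eigenvalues as in (\ref{2.2}) gives two estimates:
\begin{itemize}
\item $q_0$ is coercive on a closed subspace $P\subset L_J$ of codimension at most $n\kappa|J|/\pi+2n$;
\item $q_\alpha$ has index at least $n(\kappa+\alpha)|J|/\pi-4n$ on $L_J$.
\end{itemize}

Let $W=\{\eta\mid q_0(\eta,P)=0\}$. Then $L^2(J,V)=W\oplus P$ and $\dim W\le n\kappa|J|/\pi+4n$. If $|J|\ge\lambda:=9\pi/\alpha$, the index of $q_\alpha$ exceeds $\dim W$. So there is $\xi\in L_J$ with $q_\alpha(\xi,\xi)<0$ and $q_\alpha(W,\xi)=0$.

By (\ref{2.4}), shrinking the $P$-component deforms $\{\Psi^0<0\}$ into its subset where $u|_J\in W$. For such $u$ and $0\le\tau\le1$,
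\[
\Psi^\alpha((1-\tau)u+\tau\xi)=(1-\tau)^2\Psi^\alpha(u)+\tfrac{\tau^2}2q_\alpha(\xi,\xi)<0 .
\]
This is the required null-homotopy.

Now take $T_0\ge2(\lambda+1)$, and choose $|J|\in[\lambda,\lambda+1]$ with $a(T-|J|)\notin\S$. Put $a'=a(1-|J|/T)\ge1/2$. The coefficients $a_\tau=(1-\tau)a_J+\tau a'$ are at most $a$ and have the same integral, so they are all regular.

For small $\varepsilon>0$ and $\tau'$ near $\tau$, the inclusion $X_{T,0}(a_\tau-\varepsilon)\subset X_{T,0}(a_{\tau'})$ is a homotopy equivalence, by Lemma 2.2. So the image of $\widetilde H_*(X_{T,0}(a_\tau))$ in $\widetilde H_*(X_{T,0}(a))$ does not depend on $\tau$. It is zero for $\tau=0$, and hence for $\tau=1$.

Therefore $\widetilde H_*(X_{T,0}(a))$ injects into $H_*(X_{T,0}(a),X_{T,0}(a'))$. By Lemma 2.3, the dimension of the latter is at most $c_1\nu(aT)$, with $c_2=A(\lambda+1)$. \hb

\section{Equivariant Morse theory and a Smith inequality}

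Let $v\in H^2(BG)$ be the Euler class of a faithful character $\chi:G\to S^1$. The ring $H^*(BG)$ has dimension one in each degree, and it is a free $\F[v]$-module of rank two. For a regular coefficient $a$, consider the classifying homomorphism
\[
H^*(BG)\longrightarrow H^*(X_{T,j}(a)/G).
\]
Let $\ind_{T,j}(a)$ be the dimension of its image and $B_{T,j}(a)$ the dimension of its cokernel. The index does not decrease under equivariant inclusions. It equals $d$ for the unit sphere of a free representation of dimension $d$.

\medskip
{\bf Lemma 3.1.} {\it For regular constants $a\in[1,A]$ we have
\[
n(\kappa+a\alpha)T/\pi-2n\le\ind_{T,j}(a)\le n(\kappa+a\beta)T/\pi+2n .
\]
When $a$ crosses one critical value, $\ind_{T,j}(a)$ increases by at most $2$.}

{\bf Proof.} The set $X_{T,j}(a)$ lies between the negative sets of the quadratic forms with $b=a\alpha$ and $b=a\beta$. So the first claim follows from (\ref{2.2}).

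For the second, let $a_-<a_+$ be regular values on either side of the critical value, and let $I_\pm$ be the kernels of the classifying homomorphisms. The set $X_{T,j}(a_+)$ deforms equivariantly into $X_{T,j}(a_-)\cup\mathcal U$, where $\mathcal U$ is a tubular neighborhood of the critical circles. The class $v$ vanishes on $\mathcal U/G$, which has the homotopy type of a union of circles. Hence $vI_-\subset I_+\subset I_-$. Since $I_-$ is free of rank two over $\F[v]$, we get $\dim I_-/I_+\le2$. \hb

For an invariant open subset $U$ of a Hilbert $G$-space $\H$, put $M(U)=H^*_G(\H,U)$. This is a graded $\F[v]$-module. For $U=X_{T,j}(a)$ with $a$ regular, the exact sequence of the pair shows that:
\begin{itemize}
\item $M(U)$ is finitely generated of rank two;
\item its torsion submodule is the kernel of $M(U)\to H^*(BG)$;
\item this torsion submodule has dimension $B_{T,j}(a)$.
\end{itemize}
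For a graded $\F[v]$-module $M$, let $\mathrm e(M)$ be the least integer $r\ge0$ such that $v^r$ kills the torsion of $M$. If the kernel and the cokernel of a homomorphism $M\to M'$ are killed by $v^r$, then
\begin{equation}\label{3.1}
|\mathrm e(M)-\mathrm e(M')|\le r .
\end{equation}

{\bf Proposition 3.2.} {\it For $T\in\N$ and every regular constant $a\in[1,A]$, we have $\mathrm e(M(X_{T,0}(a)))\le8n$.}

{\bf Proof.} The idea is to run the flow forward and then backward. Choose a small $\varepsilon>0$ such that $-a-\varepsilon$ is regular, and put $X_1=X_{T,0}(a)$ and $X_2=X_{T,0}(-a-\varepsilon)$. Identify
\[
\H=L^2([0,2T],V)=\H_{T,0}\oplus\H_{T,0}=\H_{2T,0}.
\]
Let $U'\subset\H$ be the set where $\Psi_a(u_1)+\Psi_{-a-\varepsilon}(u_2)<0$. Let $U''=X_{2T,0}(\tilde a)$, where $\tilde a$ equals $a$ on $[0,T]$ and $-a-\varepsilon$ on $[T,2T]$.

{\it (i) $M(U'')$ is torsion free.} The integral of $\tilde a$ is $-\varepsilon T\notin\S$. By Lemma 2.2 we may replace $\tilde a$ by the constant $-\varepsilon/2$. For small $\varepsilon$ we may then deform $H$ linearly to $|z|^2/2$, because the periods of non-constant periodic orbits have a uniform positive lower bound along this deformation. So $U''$ is $G$-homotopy equivalent to the sphere of a complex representation. The claim follows from the Thom isomorphism.

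{\it (ii) $\mathrm e(M(U'))\le4n$.} Let $L\subset\H$ be the kernel of the equivariant surjection
\[
\H\to V\oplus V,\qquad u\mapsto\Big(\int_0^Te^{i\kappa s}u\,ds,\ \int_T^{2T}e^{i\kappa s}u\,ds\Big).
\]
By (\ref{2.1}) the two functionals agree on $L$, so $U'\cap L=U''\cap L$.

Let $U$ be $U'$ or $U''$, and consider the exact sequence of the triple
\[
(\H,\ U\cup(\H\setminus L),\ U).
\]
By the Thom isomorphism, $H^*_G(\H,U\cup(\H\setminus L))$ is a shift of $H^*_G(L,U\cap L)$. By excision, the third term is $H_G^*(\H\setminus L,U\setminus L)$. This term is killed by $v^{2n}$, since $\H\setminus L$ is equivalent to the free $G$-sphere $S^{4n-1}$. Applying (\ref{3.1}) twice and using (i), we obtain (ii).

{\it (iii) Passing to one factor.} Consider the inclusion
\[
U'\subset(X_1\times\H_{T,0})\cup(\H_{T,0}\times X_2).
\]
It is a homotopy equivalence over each of the two open sets on the right, as one sees by shrinking the other variable to $0$. Over their intersection it is the identity. By Mayer--Vietoris and the K\"unneth formula,
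\[
H^*_{G\times G}(\H,U')=M(X_1)\otimes_\F M(X_2).
\]

Over the Borel construction of $G\times G$, take the circle bundle of the character $(g_1,g_2)\mapsto\chi(g_1g_2^{-1})$. Let $\widehat M$ be the cohomology of the resulting pair. The Euler class of the bundle is $v\otimes1-1\otimes v$. So the Gysin sequence embeds $M(X_1)\otimes_{\F[v]}M(X_2)$ in $\widehat M$. As $M(X_2)$ has a free summand,
\[
\mathrm e(M(X_1))\le\mathrm e(\widehat M).
\]

The total space of this circle bundle also fibers over $S^1/\chi(G)$. The fiber is the Borel construction of the diagonal subgroup, and the monodromy $\sigma$ is induced by a generator of $G\times\{1\}$. So $\widehat M$ is an extension of the kernel of $\sigma-1$ on $M(U')$ by a shift of its cokernel.

The map $\sigma$ acts trivially on $H^*(BG)$. Hence $\sigma-1$ takes values in the torsion submodule of $M(U')$. By (ii), the torsion of both the kernel and the cokernel is killed by $v^{4n}$. Thus $\mathrm e(\widehat M)\le8n$. \hb

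{\bf Proposition 3.3.} {\it There is a constant $c_3$ such that $\int_1^AB_{T,0}(a)\,da\le c_3$ for all integers $T\ge T_0$.}

{\bf Proof.} Let $a$ be regular, and put $X=X_{T,0}(a)$ and $M=M(X)$. By the Gysin sequence, $M/vM$ embeds in the cohomology of the pair $(\H_{T,0},X)\times_GS^1$. This pair fibers over a circle with fiber $(\H_{T,0},X)$. Hence $M$ has at most $2\dim\widetilde H^*(X)$ cyclic summands. By Proposition 3.2 and Lemma 2.4,
\[
B_{T,0}(a)\le16n\,c_1\,\nu(aT).
\]
There are at most $AT\sum_x1/T_x$ pairs $(x,k)$ with $k\in\N$ and $kT_x\le AT$. Each is counted in $\nu(aT)$ on an $a$-interval of length at most $c_2/T$. So we may take $c_3=16n\,c_1c_2A\sum_x1/T_x$, which is finite by (C). \hb

For $T\in\N$ and a constant $a$ with $aT\notin\S$, define
\begin{equation}\label{3.2}
\Delta_T(a)=\sum_{j\ne0}B_{T,j}(a)+\Big|\ind_{\ell T,0}(a)-\sum_{j\in\Z_\ell}\ind_{T,j}(a)\Big| .
\end{equation}
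This is a non-negative integer. It is constant on each interval of $[1,A]\setminus T^{-1}\S$.

\medskip
{\bf Proposition 3.4.} {\it We have $B_{\ell T,0}(a)\ge B_{T,0}(a)+\Delta_T(a)$.}

{\bf Proof.} We work in the finite dimensional models. Let
\[
Y=X_{\ell T,0}(a)/G,\qquad Y_j=X_{T,j}(a)/G,
\]
with total Betti numbers $b$ and $b_j$. Put $I=\ind_{\ell T,0}(a)$ and $I'=\sum_j\ind_{T,j}(a)$.

Translation by $T$ generates an action of $Z=\Z_\ell$ on $Y$. It is part of a circle action, so it is trivial on $H^*(Y)$. The class of $u$ is fixed exactly when $u(s+T)=g^ju(s)$ for some $j$. On such loops, the functional of length $\ell T$ is $\ell$ times that of length $T$. Thus
\[
Y^Z=\bigsqcup_jY_j .
\]
For $r>\dim Y$, restriction gives $H^r_Z(Y)\cong H_Z^r(Y^Z)$; see \cite[Chapter VII]{Bre}. This group has dimension $\sum_jb_j$.

Consider the image of $H^r(BG\times BZ)$ in $H^r_Z(Y)$. The set $X_{T,j}(a)$ is fixed pointwise by a subgroup $Z_j$ with $G\times Z=G\times Z_j$. Therefore the image of $H^r(BG\times BZ)$ in
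\[
H^r_Z(Y_j)=H^r(Y_j\times BZ_j)
\]
has dimension $\ind_{T,j}(a)$. So the image in $H^r_Z(Y)$ has dimension at most $I'$.

Now use the Borel spectral sequence
\[
E_2=H^*(BZ)\otimes H^*(Y)\ \Longrightarrow\ H^*_Z(Y).
\]
In total degree $r$, the term $E_2$ has dimension $b$. It contains an $I$-dimensional subspace spanned by the classes $y'\otimes y|_Y$, with $y'\in H^*(BZ)$ and $y\in H^*(BG)$. These classes are permanent cycles. Their images in $E_\infty$ are leading terms of classes coming from $H^r(BG\times BZ)$, so these images span a space of dimension at most $I'$.

Consequently the differentials entering total degree $r$ have total rank at least $I-I'$. The same argument in degree $r+1$ bounds the total rank of the differentials leaving degree $r$. Hence
\[
b-\sum_jb_j\ge2\max\{I-I',0\}.
\]
Subtracting $I-I'$ from both sides gives $B_{\ell T,0}(a)-\sum_jB_{T,j}(a)\ge|I-I'|$, as required. \hb

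\section{Proof of the main theorems}

We first note that most points of $\S$ are uniformly isolated.

\medskip
{\bf Lemma 4.1.} {\it Assume {\rm (C)}. For each $\varepsilon>0$ there is $\delta>0$ such that, for all large $t$, at most $\varepsilon t$ points of $\S\cap(0,t]$ lie within distance $\delta$ of another point of $\S$.}

{\bf Proof.} Since $\sum_x1/T_x<\infty$, there is a union $\S_0$ of finitely many of the progressions $\frac{T_x}\ell\Z$ such that $\S\setminus\S_0$ has at most $\varepsilon t/4$ points in $(0,t+1]$, for all $t\ge1$.

Consider two of these progressions. If their steps are commensurable, their union has a positive minimal gap. If not, then by equidistribution the points of one lying within $2\delta$ of the other have density $O(\delta)$. So for small $\delta<1$ and large $t$, at most $\varepsilon t/4$ points of $\S_0\cap(0,t]$ are within $2\delta$ of another point of $\S_0$.

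Each point of $\S\setminus\S_0$ is within $\delta$ of at most one of the remaining points of $\S_0\cap(0,t]$. Adding the three contributions proves the lemma. \hb

{\bf Proof of Theorem 1.6.} Choose $k_0$ with $\ell^{k_0}\ge T_0$. Outside a countable set of $a$, Proposition 3.4 holds for all $T=\ell^k$ at once. Summing over $k$, integrating, and using Proposition 3.3, we get
\begin{equation}\label{4.1}
\sum_{k\ge k_0}\int_1^A\Delta_{\ell^k}(a)\,da\le c_3 .
\end{equation}

Let $T=\ell^k$ be large. Choose regular values $a_0$ near $1.1$ and $a_1$ near $0.9A$. Recall that $A\alpha=2\beta$. By Lemma 3.1, there is $c>0$, independent of $k$, such that $\ind_{T,1}$ jumps at no fewer than $2cT$ values in $(a_0,a_1)$.

By Lemma 4.1 there is $\delta>0$, also independent of $k$, such that at least $cT$ of these values $a_*$ have distance more than $\delta/T$ from every other point of $T^{-1}\S$. Suppose that $\Delta_T\ge1$ on at least one side of each such $a_*$. Then
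\[
\int_1^A\Delta_T(a)\,da\ge cT\cdot\frac{\delta}{2T}=\frac{c\delta}2 .
\]
By (\ref{4.1}) this fails for large $k$. Hence there are $T$ and $a_*$ such that $\ind_{T,1}$ jumps at $a_*$ and $\Delta_T$ vanishes on both sides of $a_*$.

Take $a_-<a_*<a_+$ close to $a_*$, and write $Y_j^\pm=X_{T,j}(a_\pm)/G$. For $j\ne0$ we have $B_{T,j}(a_\pm)=0$. So $H^*(Y_j^+)\to H^*(Y_j^-)$ is onto, and
\[
\dim H^*(Y_j^+,Y_j^-)=\ind_{T,j}(a_+)-\ind_{T,j}(a_-).
\]
The last term of (\ref{3.2}) also vanishes at $a_\pm$, and $\ind_{T,0}$ is non-decreasing. With Lemma 3.1 this gives
\begin{equation}\label{4.2}
0<\sum_{j\ne0}\dim H^*(Y_j^+,Y_j^-)\le\ind_{\ell T,0}(a_+)-\ind_{\ell T,0}(a_-)\le2 .
\end{equation}
The sum in (\ref{4.2}) is the total dimension of the local groups of all critical circles at level $a_*$ in the quotient problems with $j\neq0$. By (\ref{2.3}), each of these groups has even dimension. So exactly one of these circles has a non-zero local group. Let $x$ be the closed characteristic to which it belongs.

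Let $\gamma$ be a symmetry of $\Sigma$ normalizing $G$. It acts on loops by $u(s)\mapsto\gamma u(s)$ if it is unitary, and by $u(s)\mapsto\gamma u(-s)$ if it is anti-unitary. In both cases this action commutes with $D$, preserves $\Psi_a$ for constant $a$, and maps $G$-orbits to $G$-orbits. It also permutes the spaces $\H_{T,j}$ with $j\ne0$. So it carries the critical circle of $x$ to that of $\gamma x$, and the two local groups are isomorphic. By uniqueness, $\gamma x=x$. \hb

{\bf Lemma 4.2.} {\it If a group $\Gamma$ of symmetries maps a closed characteristic $x$ to itself, then $\Gamma$ preserves a complex line, and each anti-unitary element of $\Gamma$ fixes a point of $x$.}

{\bf Proof.} Parametrize $x$ by a solution $z(s)=\sum_mz_me^{2\pi ims/T_x}$ of (\ref{1.1}). For $\gamma\in\Gamma$ there is $s_0$ with $\gamma z(s)=z(s_0+s)$ if $\gamma$ is unitary, and $\gamma z(s)=z(s_0-s)$ if $\gamma$ is anti-unitary. In both cases, comparing Fourier coefficients gives
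\[
\gamma z_m=e^{2\pi ims_0/T_x}z_m .
\]
So any non-zero $z_m$ spans an invariant complex line. In the anti-unitary case, $\gamma$ fixes $z(s_0/2)$. \hb

{\bf Proof of Theorems 1.1, 1.2 and 1.3.} It suffices to show that (C) is incompatible with the hypotheses of Theorems 1.1 and 1.2.

We use the following reduction. Let $g$ be a unitary symmetry with fixed subspace $V^g\neq0$. Then $\nabla H$ is tangent to $V^g$. So $\Sigma\cap V^g$ is a star-shaped hypersurface in $V^g$, and its closed characteristics are those of $\Sigma$ lying in $V^g$, with the same periods. Its linearized Poincar\'e maps are restrictions of those of $\Sigma$. Hence it inherits (C). We may therefore argue with a counterexample of least dimension.

{\bf Case 1.} {\it $\Sigma$ has an anti-unitary symmetry $\tau$ without non-zero fixed vectors.}

Then $\tau^2\ne1$, since an anti-unitary involution has non-zero fixed vectors. The closure of $\langle\tau^2\rangle$ is a non-trivial compact abelian Lie group of unitary symmetries commuting with $\tau$. Let $g$ be an element of prime order in this group.

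The proper subspace $V^g$ is $\tau$-invariant, so it is zero by minimality. By Theorem 1.6, $\tau$ preserves a closed characteristic. By Lemma 4.2, $\tau$ fixes a point of it. This is a contradiction.

{\bf Case 2.} {\it $\Sigma=-\Sigma$, and $\Gamma$ preserves no complex line.}

The symmetry $g=-1$ has order two, has no non-zero fixed vector, and commutes with $\Gamma$. By Theorem 1.6 and Lemma 4.2, $\Gamma$ preserves a complex line. This is a contradiction.

{\bf Case 3.} {\it $\Gamma$ is finite and supersolvable, and preserves no complex line.}

Let $\Gamma_0$ be the normal subgroup of unitary elements of $\Gamma$. It is non-trivial. Otherwise $\Gamma$ would be trivial or generated by an anti-unitary involution, and would preserve a line.

Take a minimal normal subgroup $G=\langle g\rangle$ of $\Gamma$ contained in $\Gamma_0$. It has prime order, because $\Gamma$ is supersolvable. The proper subspace $V^g$ is $\Gamma$-invariant, and $\Gamma$ acts on it through a supersolvable group preserving no complex line. So $V^g=0$ by minimality. Theorem 1.6 and Lemma 4.2 again give a $\Gamma$-invariant complex line, which is a contradiction. \hb

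\end{document}
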